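\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\DeclareMathOperator{\NChow}{NChow}
\DeclareMathOperator{\Mix}{KMM}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
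\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\fib}{fib}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\too}{\longrightarrow}

\begin{document}

\title[Noncommutative motives and Orlov's embedding conjecture]{Noncommutative motives and Orlov's embedding conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every isometry between the noncommutative Chow motives of two smooth proper dg categories is induced by a fully faithful functor, after exceptional objects are added to the target. It follows that motives decide which dg categories can be built from a given one, and which ones are geometric. We then disprove Orlov's conjecture that an embedding $\mathrm{D}^b(X)\subset \mathrm{D}^b(Y)$ makes a Tate twist of the Chow motive of $X$ a direct summand of the Chow motive of $Y$. One can take for $X$ the product of an elliptic curve with $\bbP^3$.
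\end{abstract}
\maketitle

\section{Embeddings}

Let $k$ be a field. Kontsevich \cite{IAS} attached to every smooth proper dg category $\cA$ over $k$ a motive $U(\cA)$. It lives in the idempotent complete additive category $\NChow_k$ of noncommutative Chow motives, where
\[
\Hom_{\NChow_k}(U(\cA),U(\cB))=K_0\Fun(\cA,\cB)=K_0(\cA^\op\otimes\cB)\,.
\]
If $\cA$ embeds fully faithfully in $\cB$, then $U(\cA)$ is a direct summand of $U(\cB)$. This is how motives are usually applied: they obstruct embeddings. In this note we use them to produce embeddings.

A functor $F$ between smooth proper dg categories has a left adjoint $F^L$ and a right adjoint $F^R$. The operation $F\mapsto F^R$ is exact, so it induces an operation $f\mapsto f^\dagger$ on morphisms between their motives.

\begin{definition}
A morphism $f:U(\cA)\to U(\cC)$ is an \emph{isometry} if $f^\dagger f=\id$. An \emph{exceptional extension} of $\cC$ is a smooth proper dg category $\cC'$ which contains $\cC$ as a full subcategory, and in which the orthogonal of $\cC$ has a full exceptional collection.
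\end{definition}

Every fully faithful functor induces an isometry. Our first result is a converse.

\begin{theorem}\label{thm:main}
Let $\cA$ and $\cC$ be smooth proper dg categories and let $f:U(\cA)\to U(\cC)$ be an isometry. Then there exist an exceptional extension $\iota:\cC\to\cC'$ and a fully faithful functor $F:\cA\to\cC'$ with $[\iota^RF]=f$.
\end{theorem}

The closest earlier result is due to Efimov \cite{Efimov}. He proved that $\cA$ embeds in a dg category with a full exceptional collection if and only if the class of its diagonal bimodule comes from $K_0(\cA^\op)\otimes K_0(\cA)$, that is, if and only if $U(\cA)$ is a sum of copies of $U(k)$. Theorem~\ref{thm:main} places no condition on the motives. Its proof relies on a relative form of Efimov's finiteness argument, which goes back to Wall and Mather \cite{Mather}.

\section{Thick subcategories}

Let $\Mix_k$ be Kontsevich's triangulated category of noncommutative mixed motives, defined with connective $K$-theory. Tabuada \cite{Weight} showed that it carries a bounded weight structure, in the sense of Bondarko \cite{Bondarko}, with heart $\NChow_k$. Together with Theorem~\ref{thm:main}, this gives a categorical meaning to generation in $\Mix_k$.

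\begin{theorem}\label{thm:main2}
For smooth proper dg categories $\cA$ and $\cB$ the following are equivalent:
\begin{itemize}
\item[(i)] $U(\cA)$ lies in the thick subcategory of $\Mix_k$ generated by $U(\cB)$ and $U(k)$;
\item[(ii)] $U(\cA)$ is a direct summand of $(U(\cB)\oplus U(k))^{\oplus n}$ for some $n$;
\item[(iii)] $\cA$ embeds fully faithfully in a smooth proper dg category having a semi-orthogonal decomposition into copies of $\cB$ and of $\Perf(k)$.
\end{itemize}
\end{theorem}

Following Orlov \cite{Gluing}, call $\cA$ \emph{geometric} if it embeds fully faithfully in $\Perf(X)$ for some smooth projective $k$-scheme $X$. This property depends only on the motive.

\begin{corollary}\label{cor:geometric}
A smooth proper dg category $\cA$ is geometric if and only if $U(\cA)$ lies in the thick subcategory of $\Mix_k$ generated by the smooth projective $k$-schemes.
\end{corollary}

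\section{Chow motives}

Write $M(X)_\bbQ$ for the rational Chow motive of a smooth projective variety $X$. The noncommutative motive of $X$ remembers $M(X)_\bbQ$ only modulo Tate twists; see \cite{CvsNC}. An embedding $\Perf(X)\subset\Perf(Y)$ therefore makes $M(X)_\bbQ$ a summand of a finite sum of Tate twists of $M(Y)_\bbQ$. Orlov \cite{Motives} conjectured that a single twist suffices.

\medskip
\noindent\textbf{Conjecture} (Orlov). \emph{If there is a fully faithful functor $\Perf(X)\to\Perf(Y)$, then $M(X)_\bbQ(j)$ is a direct summand of $M(Y)_\bbQ$ for some $j\in\bbZ$.}
\medskip

He proved this when $X$, $Y$ and the support of the kernel have the same dimension. The conjecture also holds for the embeddings attached to projective bundles and blow-ups. Theorem~\ref{thm:main} suggests that it fails in general, since an isometry need not respect the relative positions of cohomological degrees. The difficulty is geometric. The standard way of realizing an exceptional extension inside a variety uses projective bundles, and these put back all the missing Tate twists. Our main application avoids this. Below, $H^*$ is the $\ell$-adic cohomology over $\overline{k}$.

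\begin{theorem}\label{thm:main3}
Let $E$ be an elliptic curve over an infinite field $k$ of characteristic $\neq2$. Let $\cA$ be a smooth proper dg category whose motive is a direct summand of $U(\Perf(E))^{\oplus n}$ for some $n$. Then there exist a geometrically connected smooth projective variety $Y$, an integer $N$ and a fully faithful functor $\cA\to\Perf(Y)$ such that
\[
H^j(Y)=0\qquad\text{for all odd } j\notin\{2N+1,\,2N+3,\,2N+5\}\,.
\]
\end{theorem}

The theorem applies to $X=E\times\bbP^d$, whose noncommutative motive is the sum of $d+1$ copies of that of $E$. This variety has non-zero cohomology in the $d+1$ odd degrees $1,3,\ldots,2d+1$. Hence:

\begin{corollary}\label{cor:orlov}
Orlov's conjecture is false over every infinite field of characteristic $\neq 2$. For every $d\geq3$, the category $\Perf(E\times\bbP^d)$ embeds fully faithfully in $\Perf(Y)$ for a smooth projective variety $Y$ such that no Tate twist of $M(E\times\bbP^d)_\bbQ$ is a direct summand of $M(Y)_\bbQ$.
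\end{corollary}

The obstruction is already numerical: no even shift of the Betti numbers of $E\times\bbP^d$ is bounded by those of $Y$. The proof gives no bound on $\dim Y$. It does not address Orlov's companion conjecture on \emph{equivalences} of derived categories, nor the derived invariance of Hodge numbers; see \cite[\S1]{Konovalov} for the current status of the latter.

\section{Proofs}

\subsection*{Preliminaries}
We work in the $\infty$-category of small idempotent complete $k$-linear stable $\infty$-categories, that is, with dg categories up to Morita equivalence. Pushouts, tensor products, $\Hom$'s and functors on sheaves are derived. Every smooth proper dg category has a generator whose class in $K_0$ is zero, since a generator $G$ can be replaced by $G\oplus G[1]$. We use the following consequence of Thomason's theorem \cite[Thm.~2.1]{Thomason}.
\begin{itemize}
\item[(T)] A dense strictly full triangulated subcategory contains every object whose class in $K_0$ is zero.
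\end{itemize}

The \emph{gluing} $\Gl(\rho)$ of a functor $\rho:\cW\to\cC$ is generated by full copies of $\cC$ and $\cW$, with
\[
\Hom(c,w)=0\,,\qquad \Hom(w,c)=\Hom(\rho w,c)\,.
\]
A functor $\Gl(\rho)\to\cD$ is the same as a pair of functors $F:\cC\to\cD$ and $G:\cW\to\cD$ with a natural transformation $G\Rightarrow F\rho$. Hence, for every functor $h:\cC\to\cC_1$,
\begin{equation}\label{eq:pushout}
\cC_1\sqcup_\cC\Gl(\rho)\simeq\Gl(h\rho)\,.
\end{equation}
A gluing of smooth proper dg categories is smooth and proper. A dg category with a two-term semi-orthogonal decomposition is determined by the two components and the bimodule of morphisms between them. For these two facts see \cite[\S4]{KL}.

For $\cW=\Perf(k)$ and $\rho(k)=M$ we write $\cC[M]$ for the gluing. It is obtained from $\cC$ by freely adjoining an object $s$ and a morphism $s\to M$, and $s$ is exceptional. The exceptional extensions of $\cC$ are the results of finitely many such steps. Equivalently, they are the gluings $\Gl(\rho)$ in which $\cW$ is proper and has a full exceptional collection.

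Given a functor $Q:\cC\to\cA$, extend it to ind-completions and let $Q^R$ be its right adjoint. Put $\theta_\cA(\cC):=QQ^R$, regarded as an $\cA$-bimodule. For a map of dg algebras $R\to S$ this is $S\otimes_RS$. We call $Q$ an \emph{epimorphism} if the counit $QQ^R\to\id$ is invertible. Verdier localizations, followed by idempotent completion, are epimorphisms.

\begin{lemma}\label{lem:epi}
\begin{itemize}
\item[(i)] The functor $\theta_\cA$ preserves pushouts of dg categories over $\cA$.
\item[(ii)] Epimorphisms are stable under composition and cobase change.
\item[(iii)] If $Q:\cC\to\cA$ is an epimorphism between smooth proper dg categories, then $Q^R:\cA\to\cC$ is fully faithful.
\end{itemize}
\end{lemma}
\begin{proof}
For a colimit preserving endofunctor $\Phi$ of $\Ind(\cA)$, maps $QQ^R\to\Phi$ correspond to maps $Q\to\Phi Q$ in $\Fun(\cC,\Ind(\cA))$. This construction sends pushouts in the variable $\cC$ to pullbacks, which proves (i).

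If $\cC\to\cC_1$ is an epimorphism over $\cA$, then $\theta_\cA(\cC)\simeq\theta_\cA(\cC_1)$. This gives stability under composition. For cobase change along $\cC\to\cD$, apply (i) with $\cA=\cD\sqcup_\cC\cC_1$. Item (iii) holds because the counit is invertible.
\end{proof}

\begin{definition}
To \emph{attach a cell} to $\cC$ means to adjoin freely a null-homotopy of a morphism $r:X\to X'$, where $[X]=[X']=0$ in $K_0(\cC)$. A functor is \emph{cellular} if it is a finite composite of cell attachments.
\end{definition}

Cellular functors are stable under composition and cobase change. The source and the target of a cellular functor need not be proper.

\subsection*{Proof of Theorem~\ref{thm:main}}
We first present $\cA$ by finitely many cells over $\cC$. We then trade each cell for one exceptional object. The mapping torus argument in the next proof is adapted from \cite{Efimov,Mather}.

\begin{proposition}\label{prop:torus}
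Let $Q:\cC\to\cA$ be a functor between smooth proper dg categories whose image generates $\cA$. Choose a generator $G$ of $\cC$ with $[G]=0$, and put
\[
R=\End(G)\,,\qquad S=\End(QG)\,,\qquad L=\fib(S\otimes_RS\to S)\,.
\]
Let $T_S(L[1])$ be the tensor algebra over $S$ of the bimodule $L[1]$.
\begin{itemize}
\item[(i)] The composite $\cC\to\cA=\Perf(S)\to\Perf(T_S(L[1]))$ is cellular.
\item[(ii)] If $[QQ^R]=[\id]$ in $K_0\Fun(\cA,\cA)$, then $Q$ is cellular.
\end{itemize}
\end{proposition}
\begin{proof}
Call a map of dg algebras \emph{finite} if it is a finite composite of cobase changes of the augmentations $k\langle y\rangle\to k$, with $y$ of any degree. A functor out of $\Perf(R)$ is an object together with an algebra map from $R$ to its endomorphisms. Since $[G]=0$, a finite map out of $R$ thus induces a cellular functor.

We claim that if $R\to P$ is finite, then so is the fold map $P\sqcup_RP\to P$. The fold map of $k\langle y\rangle\to k$ is $k\langle x\rangle\to k$, which is finite, and fold maps commute with cobase change. For a composite $R\to P_1\to P$ the fold map factors as $P\sqcup_RP\to P\sqcup_{P_1}P\to P$, and the first arrow is a cobase change of $P_1\sqcup_RP_1\to P_1$. The claim follows by induction.

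The dg algebras $R$ and $S$ are homotopically finitely presented \cite[Cor.~2.12 and 2.13]{TV}. So $S$ is a compact object among dg algebras under $R$. Hence there are a finite map $R\to P$ and maps $i:S\to P$, $p:P\to S$ under $R$ with $pi\simeq\id$. Let $T$ be the coequalizer of $\id,ip:P\rightrightarrows P$ under $R$. The map $P\to T$ is a cobase change of the fold map, so $R\to T$ is finite.

Let $D$ be a dg algebra under $R$. Then $\Map_R(T,D)$ is the space of homotopy fixed points of $p^*i^*$ on $\Map_R(P,D)$. It is naturally equivalent to the space of homotopy fixed points of $i^*p^*\simeq\id$ on $\Map_R(S,D)$, which is $\Map_R(S,D^{S^1})$. Now $D^{S^1}=D\otimes C^*(S^1;k)$ is the trivial square-zero extension $D\oplus D[-1]$. A map $S\to D\oplus D[-1]$ under $R$ is a map $S\to D$ under $R$ together with a map of $S$-bimodules $L\to D[-1]$; see \cite[Thm.~7.3.5.1]{HA}. Therefore $T\simeq T_S(L[1])$ under $R$, which proves (i).

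Under the hypothesis of (ii), the perfect bimodule $L$ has class zero. By (T), $L[1]$ is a finite iterated extension of shifts of the free bimodule $S\otimes S$. So there are bimodules $L[1]=L_0\to L_1\to\cdots\to L_m=0$, where $L_{j+1}$ is the cone of a map from a shift of $S\otimes S$ to $L_j$. Each map $T_S(L_j)\to T_S(L_{j+1})$ is a cobase change of some $k\langle y\rangle\to k$. Hence $T\to S$ is finite, and so is the composite $R\to T\to S$.
\end{proof}

\begin{lemma}\label{lem:cellular}
If $f:U(\cA)\to U(\cC)$ is an isometry and $\cC\neq0$, then there is a cellular functor $Q:\cC\to\cA$ with $[Q^R]=f$.
\end{lemma}
\begin{proof}
Represent $f$ by a functor $F_0$. Let $G$ and $X$ be generators of $\cC$ and $\cA$, and put
\[
Q:=F_0^L\oplus\big(\Hom(G,-)\otimes(X\oplus X[1])\big)\,.
\]
The image of $Q$ generates $\cA$. The second summand has class zero, so $[Q^R]=f$ and $[QQ^R]=[F_0^LF_0]$. The functor $F_0^LF_0$ is left adjoint to $F_0^RF_0$, whose class is $[\id]$. Hence $[QQ^R]=[\id]$, and Proposition~\ref{prop:torus}(ii) applies.
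\end{proof}

\begin{lemma}\label{lem:direct}
Let $\cC$ be smooth and proper and let $\cC\to\cB$ be cellular. Then this functor extends to an epimorphism $\cC'\to\cB$ from an exceptional extension $\cC'$ of $\cC$.
\end{lemma}
\begin{proof}
Let $\cC=\cB_0\to\cdots\to\cB_m=\cB$ be the cell attachments. We construct exceptional extensions $\cC_j$ of $\cC$ and functors $Q_j:\cC_j\to\cB_j$ under $\cC$, such that $\cB_j$ is the idempotent completion of $\cC_j/\ker Q_j$. Take $\cC_0=\cC$.

Suppose that $\cB_{j+1}$ is obtained by adjoining a null-homotopy of $r$. By (T), the source and the target of $r$ lie in the dense subcategory $\cC_j/\ker Q_j$. By the calculus of fractions, $r$ is isomorphic to $Q_j(\tilde r)$ for a morphism $\tilde r:X\to X'$ of $\cC_j$. Put $M=\fib(\tilde r)$ and $\cC_{j+1}=\cC_j[M]$. Let $K$ be the cone of the composite $s\to M\to X$.

Consider functors $\cC_{j+1}\to\cD$ which annihilate $\ker Q_j$ and $K$. Such a functor consists of a functor $F:\cB_j\to\cD$ and a morphism $d\to FQ_j(M)$ whose composite to $FQ_j(X)$ is invertible. The latter datum is a section of $FQ_j(M)\to FQ_j(X)$, that is, a null-homotopy of $F(r)$. So the quotient of $\cC_{j+1}$ by $\ker Q_j$ and $K$ has the universal property of $\cB_{j+1}$.
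\end{proof}

We can now prove the theorem. If $\cC=0$, replace it by its exceptional extension $\Perf(k)$. Choose $Q$ as in Lemma~\ref{lem:cellular}, and extend it by Lemma~\ref{lem:direct} to an epimorphism $Q':\cC'\to\cA$. By Lemma~\ref{lem:epi}(iii), the functor $F:=Q'^R$ is fully faithful. Moreover $\iota^RF\simeq Q^R$ has class $f$. \qed

\subsection*{Proof of Theorem~\ref{thm:main2}}
The next lemma turns any direct summand into an isometric one. Let $\bbF_1$ be the blow-up of $\bbP^2$ at a rational point.

\begin{lemma}\label{lem:isometry}
Let $\cA$ and $\cB$ be smooth and proper. If $U(\cA)$ is a direct summand of $U(\cB)$, then there is an isometry $U(\cA)\to U(\cB\otimes\Perf(\bbF_1)^{\times3})$.
\end{lemma}
\begin{proof}
Let $\epsilon$ be the exceptional curve of $\bbF_1$ and $h$ the class of a line. Put $a=\cO$, $b=\cO(\epsilon)$ and $c=\cO(h)\oplus\cO[1]$. Their Euler pairings satisfy
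\[
\chi(a,a)=\chi(b,b)=\chi(a,b)=1\,,\qquad\chi(b,a)=0\,,\qquad\chi(c,c)=2-3=-1\,.
\]
The objects $w_1=(a,c,0)$ and $w_2=(b,0,c)$ of $\Perf(\bbF_1)^{\times3}$ therefore have $\chi(w_1,w_2)=1$, and their three other pairings vanish.

Choose functors $G:\cA\to\cB$ and $H:\cB\to\cA$ with $[HG]=[\id]$. Put $F_1=H^L$, $F_2=G$ and $F=(F_1\otimes w_1)\oplus(F_2\otimes w_2)$. Then
\[
[F^RF]=\sum_{i,j}\chi(w_i,w_j)\,[F_i^RF_j]=[HG]=[\id]\,.\qedhere
\]
\end{proof}

Assume (ii). By Lemma~\ref{lem:isometry} and Theorem~\ref{thm:main}, $\cA$ embeds in an exceptional extension of $(\cB\times\Perf(k))^{\times n}\otimes\Perf(\bbF_1)^{\times3}$. Since $\Perf(\bbF_1)$ has a full exceptional collection, this gives (iii). The implication (iii)$\Rightarrow$(ii) is the additivity of $U$, and (ii)$\Rightarrow$(i) is clear.

Assume (i), and let $\cT\subset\Mix_k$ be the thick subcategory generated by $M=U(\cB)\oplus U(k)$. This object lies in the heart of the weight structure of \cite{Weight}. By \cite[Thm.~4.3.2 II and Prop.~5.2.2]{Bondarko}, $\cT$ has a weight structure whose heart consists of the summands of the objects $M^{\oplus n}$, and whose two halves are contained in those of $\Mix_k$. Choose in $\cT$ a triangle $M_1\to U(\cA)\to M_2$ with $M_1\in\cT^{w\geq1}$ and $M_2\in\cT^{w\leq0}$. The first map vanishes by orthogonality in $\Mix_k$. So $U(\cA)$ is a summand of $M_2$ and lies in $\cT^{w\leq0}$. Dually, it lies in $\cT^{w\geq0}$. This proves (ii). \qed

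\subsection*{Proof of Corollary~\ref{cor:geometric}}
The condition is necessary by additivity. If it holds, then $U(\cA)$ lies in the thick subcategory generated by $U(\Perf(X))$ for a single smooth projective scheme $X$. Apply Theorem~\ref{thm:main2} with $\cB=\Perf(X)$. The dg category in item (iii) is geometric, because a smooth proper gluing of two geometric dg categories is geometric \cite[Thm.~4.15]{Gluing}. \qed

\subsection*{Proof of Theorem~\ref{thm:main3}}
We will place a union $Z$ of copies of $E\times\bbF_1$ as a divisor in a variety $P$ without odd cohomology. Proposition~\ref{prop:descent} moves the required exceptional extension from $Z$ to $P$. Proposition~\ref{prop:host} then realizes it in a variety which contains the odd cohomology of $Z$ at most once.

\begin{proposition}\label{prop:descent}
Let $i:Z\to P$ be a closed embedding of smooth projective schemes. Suppose given a smooth projective scheme $P'$ and morphisms
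\[
Z\stackrel{i'}{\too}P'\stackrel{e}{\too}P\,,\qquad r:P'\too Z\,,
\]
where $e$ is finite flat and \'etale along $i'(Z)$, $ei'=i$ and $ri'=\id$. Then for every cellular functor $\Perf(Z)\to\cA$ there exist an exceptional extension $\cE$ of $\Perf(P)$ and an epimorphism
\[
\Perf(Z)\sqcup_{\Perf(P)}\cE\too\cA\,.
\]
\end{proposition}
\begin{proof}
Since $e$ is finite, the image of $e^*$ generates $\Perf(P')$. Apply Proposition~\ref{prop:torus}(i) to $e^*$, and put $T=T_S(L[1])$ and $\cT=\Perf(T)$. We obtain functors
\[
\Perf(P')\stackrel{u}{\too}\cT\stackrel{v}{\too}\Perf(P')\,,\qquad vu\simeq\id\,,
\]
such that $ue^*$ is cellular. As a Fourier--Mukai kernel on $P'\times P'$, the bimodule $L=\fib(e^*e_*\to\id)$ is the ideal sheaf of the diagonal in $P'\times_PP'$. The map $e$ is \'etale along $i'(Z)$ and $ei'$ is a closed embedding. So this sheaf vanishes near $i'(Z)\times i'(Z)$, and
\begin{equation}\label{eq:vanishing}
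i'^*\circ L\circ i'_*=0\,.
\end{equation}

Put $\cT_Z=\Perf(Z)\sqcup_{\Perf(P)}\cT$. Let $\varepsilon:\cT_Z\to\Perf(Z)$ be induced by the identity and by $i'^*v$. We claim that $\varepsilon$ is an epimorphism. Write $\theta$ for $\theta_{\Perf(Z)}$ and consider
\[
\theta(\Perf(P))\too\theta(\Perf(P'))\too\theta(\cT)\,.
\]
The fibre of the first map is $i'^*Li'_*$. The triangle of $T$-bimodules
\[
T\otimes_SL[1]\otimes_ST\too T\otimes_ST\too T
\]
shows that the fibre of the second map is $i'^*Li'_*[1]$. Both maps are invertible by \eqref{eq:vanishing}. By Lemma~\ref{lem:epi}(i), the map $\id=\theta(\Perf(Z))\to\theta(\cT_Z)$ is invertible as well. This proves the claim.

Now form the pushout $\cB=\cT\sqcup_{\Perf(Z)}\cA$ along $ur^*:\Perf(Z)\to\cT$. The composite $\Perf(P)\to\cT\to\cB$ is cellular. Let $\tau:\Perf(Z)\to\cT_Z$ be the functor induced by $ur^*$. Then $\Perf(Z)\sqcup_{\Perf(P)}\cB$ is the pushout $\cT_Z\sqcup_{\Perf(Z)}\cA$ along $\tau$. We have $\varepsilon\tau\simeq i'^*r^*\simeq\id$. Hence the cobase change of $\varepsilon$ to this pushout is an epimorphism
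\[
\Perf(Z)\sqcup_{\Perf(P)}\cB\too\cA\,.
\]
Finally, Lemma~\ref{lem:direct} gives an exceptional extension $\cE$ of $\Perf(P)$ and an epimorphism $\cE\to\cB$ under $\Perf(P)$. We conclude by Lemma~\ref{lem:epi}(ii).
\end{proof}

The following lemma is a variant of Orlov's realization of gluings \cite{Gluing}. The passage from a complex to a vector bundle is in the spirit of \cite{ES}.

\begin{lemma}\label{lem:tower}
Let $P$ be a smooth projective variety with $R\Gamma(P,\cO)=k$, and let $\cE$ be an exceptional extension of $\Perf(P)$. Then there exist a tower of projective bundles $\pi:\widetilde P\to P$ and a fully faithful functor $\cE\to\Perf(\widetilde P)$ extending $\pi^*$.
\end{lemma}
\begin{proof}
A fully faithful functor $\cD\to\cD_1$ induces a fully faithful functor $\cD[M]\to\cD_1[M]$. By induction, it thus suffices to treat $\cE=\Perf(P)[M]$. So we need an exceptional object $s$ on a tower $\pi:\widetilde P\to P$ such that, functorially in $a\in\Perf(P)$,
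\begin{equation}\label{eq:s}
\Hom(\pi^*a,s)=0\,,\qquad\Hom(s,\pi^*a)\simeq\Hom(M,a)\,.
\end{equation}

After a shift, $M$ is a complex of vector bundles $V_m\to\cdots\to V_0$. Suppose that $m\geq1$, and pull $M$ back along $\pi_1:P\times\bbP^1\to P$. The differential and the two coordinates of $\bbP^1$ embed $V_m$ as a subbundle of $V_{m-1}\oplus V_m(1)^{\oplus2}$. Let $V'$ be the quotient bundle. The shorter complex $M'=(V'\to V_{m-2}\to\cdots\to V_0)$ fits in a triangle
\[
V_m(1)^{\oplus2}[m-1]\too M'\too\pi_1^*M\,.
\]
Since $R\Gamma(\bbP^1,\cO(-1))=0$, we get $\Hom(M',\pi_1^*a)\simeq\Hom(M,a)$. Repeating this, we may assume that $M$ is a vector bundle. Passing once more to $P\times\bbP^1$ and adding $\cO(1)^{\oplus2}$, we may assume that its rank is at least $2$. The tautological line subbundle $s=\cO(-1)$ on the bundle of lines in $M$ is then exceptional and satisfies \eqref{eq:s}.
\end{proof}

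\begin{proposition}\label{prop:host}
Let $P$ be a smooth projective variety with $R\Gamma(P,\cO)=k$ and without odd cohomology. Let $i:Z\to P$ be a smooth divisor and $\cE$ an exceptional extension of $\Perf(P)$. Then $\Perf(Z)\sqcup_{\Perf(P)}\cE$ is smooth and proper. It embeds fully faithfully in $\Perf(Y)$, where $Y$ is a geometrically connected smooth projective variety such that, for some $N$ and all odd $j$,
\[
\dim H^j(Y)\leq\dim H^{j-2N}(Z)\,.
\]
\end{proposition}
\begin{proof}
Write $\cE=\Gl(\rho)$ with $\rho:\cW\to\Perf(P)$. By \eqref{eq:pushout}, the pushout is $\Gl(i^*\rho)$, which is smooth and proper. Let $\cW'\subset\cE$ consist of the objects $x$ with $\Hom(x,\Perf(P))=0$. Then $\Perf(P)$ and $\cW'$ form a semi-orthogonal decomposition of $\cE$, and the fibre of $w\to\rho(w)$ lies in $\cW'$ for every $w\in\cW$.

\smallskip
\emph{Step 1: lifting $\rho$ to a fully faithful functor.} Embed $\cE$ in $\Perf(\widetilde P)$ by Lemma~\ref{lem:tower}. Choose a large $N$, a rational point $o\in\bbP^N$, and an embedding of $\widetilde P$ in a hyperplane of $\bbP^N$ not containing $o$. Together with $\pi$, it identifies $\widetilde P$ with a subvariety of $P\times\bbP^N$ of codimension $\geq2$, disjoint from $P\times\{o\}$. Let $V$ be the blow-up of this subvariety. It has no odd cohomology. Let $\phi:V\to P$ be the projection and $\sigma:P\to V$ the section given by $o$.

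Let $\Psi:\Perf(\widetilde P)\to\Perf(V)$ be pullback to the exceptional divisor followed by pushforward. By the blow-up formula \cite{Blowup}, $\Psi$ and $\phi^*$ are fully faithful and
\[
\Hom(\Psi x,\phi^*a)=0\,,\qquad\Hom(\phi^*a,\Psi x)\simeq\Hom(a,\pi_*x)\simeq\Hom(\pi^*a,x)\,.
\]
So $\phi^*\Perf(P)$ and $\Psi(\cW')$ have the same bimodule of morphisms as $\Perf(P)$ and $\cW'$ have in $\cE$. We obtain a fully faithful functor $\kappa:\cE\to\Perf(V)$ which restricts to $\phi^*$ on $\Perf(P)$ and to $\Psi$ on $\cW'$. The section $\sigma$ misses the exceptional divisor, so $\sigma^*\kappa$ annihilates $\cW'$. Hence $\sigma^*\kappa|_\cW\simeq\sigma^*\phi^*\rho\simeq\rho$. Put $g=\sigma i:Z\to V$. Since $\kappa|_\cW$ is fully faithful and $g^*\kappa|_\cW\simeq i^*\rho$, we get a fully faithful functor
\[
\Gl(i^*\rho)\too\Gl\big(g^*:\Perf(V)\to\Perf(Z)\big)\,.
\]

\smallskip
\emph{Step 2: the Cayley trick.} The point $o$ is the zero locus of a transverse section of $T_{\bbP^N}(-1)$. So $g(Z)$ is the zero locus of a transverse section $\xi$ of the pullback $\mathcal V$ to $V$ of the bundle $\cO_P(Z)\boxplus T_{\bbP^N}(-1)$, which has rank $N+1$. In the bundle of lines in $\mathcal V^\vee$, let $Y$ be the hypersurface formed by the lines which annihilate $\xi$. It is smooth, by transversality. The fibres of the projection $q:Y\to V$ are $\bbP^{N-1}$ outside $g(Z)$ and $\bbP^N$ over $g(Z)$. In particular $Y$ is geometrically connected.

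Let $p:q^{-1}(g(Z))\to Z$ be the projection and $\nu:q^{-1}(g(Z))\to Y$ the inclusion. The normal bundle of $\nu$ is $\Omega_p(1)$. Its positive exterior powers, including its determinant, are acyclic on the fibres of $p$. It follows that $\Phi=\nu_*p^*$ is fully faithful and that $\Hom(\Phi z,q^*x)=0$. The functor $q^*$ is fully faithful because $q_*\cO=\cO$; compare \cite[Prop.~2.10]{Cayley}. By adjunction,
\[
\Hom(q^*x,\Phi z)\simeq\Hom(p^*g^*x,p^*z)\simeq\Hom(g^*x,z)\,.
\]
So the images of $\Phi$ and $q^*$ generate a full copy of $\Gl(g^*)$ in $\Perf(Y)$.

\smallskip
\emph{Step 3: cohomology.} The powers of the relative hyperplane class give a map $\bigoplus_{m=0}^{N-1}\bbQ_\ell(-m)[-2m]\to q_*\bbQ_\ell$. By proper base change, its cone is $g_*\bbQ_\ell(-N)[-2N]$. Since $V$ has no odd cohomology, $H^j(Y)$ injects into $H^{j-2N}(Z)(-N)$ for odd $j$.
\end{proof}

We now prove the theorem. We may assume that $n\geq1$. Let $Z$ be the disjoint union of $3n$ copies of $E\times\bbF_1$, so that
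\[
\Perf(Z)=\Perf(E)^{\times n}\otimes\Perf(\bbF_1)^{\times3}\,.
\]
By Lemmas~\ref{lem:isometry} and \ref{lem:cellular}, there is a cellular functor $\Perf(Z)\to\cA$.

Consider the involution $(x,t)\mapsto(-x,-t)$ of $E\times\bbP^1$. Let $\Sigma'$ be the blow-up of its finite fixed locus, and let $\Sigma$ be the quotient of $\Sigma'$. Then $\Sigma$ is a smooth projective surface. The double cover $\Sigma'\to\Sigma$ is finite flat, and \'etale away from the exceptional curves. The involution acts by $-1$ on $H^1(E)$ and on $H^1(E,\cO)$. Therefore $\Sigma$ has no odd cohomology and $R\Gamma(\Sigma,\cO)=k$. The same holds for $P:=\Sigma\times\bbF_1$.

Choose $t_1,\ldots,t_{3n}\in k^\times$ with distinct squares. The curves $E\times\{t_m\}$ embed in $\Sigma$ with disjoint images, and this makes $Z$ a smooth divisor of $P$. Let $P'$ be the disjoint union of $3n$ copies of $\Sigma'\times\bbF_1$, with its natural map $e$ to $P$. Let $i'$ send the $m$-th component of $Z$ to $E\times\{t_m\}\times\bbF_1$ in the $m$-th component of $P'$. Let $r$ be given on each component by the projection $\Sigma'\times\bbF_1\to E\times\bbF_1$.

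These data satisfy the hypotheses of Proposition~\ref{prop:descent}. We obtain an exceptional extension $\cE$ of $\Perf(P)$ and an epimorphism from $\Perf(Z)\sqcup_{\Perf(P)}\cE$ to $\cA$. By Proposition~\ref{prop:host} and Lemma~\ref{lem:epi}(iii), there are fully faithful functors
\[
\cA\too\Perf(Z)\sqcup_{\Perf(P)}\cE\too\Perf(Y)\,.
\]
The odd cohomology of $Z$ is concentrated in degrees $1$, $3$ and $5$. Hence that of $Y$ is concentrated in degrees $2N+1$, $2N+3$ and $2N+5$. \qed

\end{document}
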